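# Boundedness and sharp decay for the wave equation on extremal Kerr

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solutions of the scalar wave equation on extremal Kerr with smooth compactly supported data are bounded and decay like $\tau^{-1/2}$, up to and including the event horizon. No symmetry is assumed. The nondegenerate energy stays bounded. The estimates hold with uniform constants on the whole Kerr–Newman family $a^2+e^2\le M^2$. On extremal Kerr they are sharp: generically, the $j$-th transversal derivative on the horizon has size $\tau^{j-1/2}$ along a sequence of times.

## 1. Introduction

### Previous results

Dafermos, Rodnianski and Shlapentokh-Rothman [10] proved boundedness and decay for $\Box_g\psi=0$ on subextremal Kerr, with constants that are not uniform as $|a|\to M$. Civin [8] extended this to subextremal Kerr–Newman. The extremal case without axisymmetry is singled out in [10] as the fundamental remaining problem. The following is known about it.

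* Aretakis [3] proved decay and horizon instability for axisymmetric solutions.
* Teixeira da Costa [16] proved mode stability, with quantitative bounds on compact frequency sets that avoid zero and the superradiant threshold.
* Gajic [12] treated finitely many azimuthal modes, assuming that the solution is integrable in time in a suitable sense. He obtained the rates $\tau^{-1/2}$ on the horizon and $\tau^{-1}$ away from it; the horizon rates had been predicted in [7]. Without that assumption, he proved that generically either a transversal derivative grows like $\tau^{1/2}$ or integrability fails.
* Fang, Giorgi and Wan [11] proved boundedness and $\tau^{-1/2+\delta}$ decay without symmetry on extremal Kerr–Newman with $|a|\ll M$.

For general solutions on extremal Kerr, even pointwise boundedness was open [2, §1.2.4.3]. See also [13].

### Setting

Set $M=1$, let $a^2+e^2\le1$, and put
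$$\varepsilon=\sqrt{1-a^2-e^2},\qquad r_+=1+\varepsilon,\qquad x=r-r_+,\qquad \Delta=x(x+2\varepsilon).$$
Extremal Kerr is the case $|a|=1$, $e=0$. In ingoing coordinates, $P=(r^2+a^2\cos^2\theta)\Box_g$ is
$$P=\partial_r\Delta\partial_r+2\big((r^2+a^2)\partial_v+a\partial_\varphi\big)\partial_r+2r\partial_v+a^2\sin^2\theta\,\partial_v^2+2a\partial_v\partial_\varphi+\Delta_{S^2}.$$

Let $t^*=v-r$ and fix $x_0>0$. Let $\mathcal D$ be the Fréchet space of smooth Cauchy data on $\{t^*=0,\ x\ge0\}$ supported in $x\le x_0$. The data need not vanish on the horizon $x=0$. Write $\|\psi\|_{(d)}$ for the $H^d\times H^{d-1}$ norm of the data of $\psi$.

We use the standard hyperboloidal time $\tau=v-h(r)$, where $h=2r+4\log r-\tau_0$. It is a time function, because
$$(r^2+a^2\cos^2\theta)\,g^{-1}(d\tau,d\tau)=-2h'\big(4-e^2-2(a^2+e^2)/r\big)+a^2\sin^2\theta\le-3 .$$
Choose $\tau_0$ so that $\tau=1$ at $t^*=0$, $x=x_0$. Then, in $t^*\ge0$, solutions are supported in $\tau\ge1$.

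We cover the exterior by two charts, each with a coordinate $z\in[0,1]$:
$$\text{near chart: } z=x,\ \ \psi^\flat=\psi;\qquad\qquad \text{far chart: } z=1/x,\ \ \psi^\flat=x\psi .$$
Thus $z=0$ is the horizon in one chart and null infinity in the other. From now on radial derivatives are taken at fixed $\tau$. We write $\Gamma^n$ for any product of at most $n$ factors, each $\partial_\tau$ or a standard rotation field of $S^2$.

### New results

**Theorem 1.** For all $j,n\ge0$ there are $d=d(j,n)$ and $C=C(j,n,x_0)$, independent of $(a,e)$, with the following property. If $a^2+e^2\le1$ and $\Box_g\psi=0$ with data in $\mathcal D$, then in both charts, for $t^*\ge0$ and $\tau\ge1$,
$$|\partial_z^j\Gamma^n\psi^\flat|\le C\|\psi\|_{(d)}\,\frac{\tau^{j-1/2}}{(1+z\tau)^{j+1/2}}\,\log\big(2+\min\{z\tau,1/z\}\big).\tag{1.1}$$

**Corollary 2.** The following hold uniformly in $a^2+e^2\le1$, for suitable $d$.

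1. $|\psi|\le C\|\psi\|_{(d)}\,r^{-1}\tau^{-1/2}$ everywhere, including on the horizon.
2. On compact subsets of $0<x<\infty$, $\psi$ and all its derivatives are $O(\tau^{-1})$.
3. For $\tau\ge\tau_0$, the nondegenerate energy satisfies
$$E(\tau)=\int_{S^2}\int_{r_+}^\infty\big(r^2|\partial_r\psi|^2+|\partial_\tau\psi|^2+|\nabla_{S^2}\psi|^2+|\psi|^2\big)\,dr\,d\Omega\le C\|\psi\|_{(d)}^2 .$$

The first two statements are read off from (1.1). In the third, the radial derivative in the near chart contributes at most a multiple of $\int_0^\infty(1+y)^{-3}\log^2(2+y)\,dy$, and all other terms are $O(\tau^{-1})$.

**Theorem 3.** Let $a^2+e^2=1$ and $|a|>1/2$; this includes extremal Kerr. For each $j\ge0$, all data outside a proper closed subspace $\mathcal D_j\subset\mathcal D$ satisfy
$$\limsup_{\tau\to\infty}\ \tau^{1/2-j}\sup_{S^2}|\partial_r^j\psi|_{x=0}>0 .$$
For data outside $\mathcal D_1$, the energy $E(\tau)$ does not tend to zero.

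Theorem 3 makes the growth found in [12] unconditional.

Our estimates lose finitely many derivatives, which we do not count. We do not claim an energy estimate without loss.

Apart from classical facts about ODEs and local well-posedness, we use one external result, and only qualitatively.

**Theorem S** ([10, Theorems 3.1 and 3.2] for $e=0$; [8] for $e\ne0$). Let $a^2+e^2<1$ and let $\Box_g\psi=0$ with smooth compactly supported data. Then the nondegenerate energy on $\{t^*=t\}$ is bounded for $t\ge0$. Moreover $\psi\in H^1(\{t^*\ge0,\ 0\le x\le X\})$ for every $X$.

For Kerr only [10] is needed.

### Method

Angelopoulos, Aretakis and Gajic [1] used the Couch–Torrence inversion $x\mapsto1/x$, $\psi\mapsto x\psi$ of [9] to treat the horizon of extremal Reissner–Nordström as a second null infinity. The inversion is not a conformal isometry of Kerr. After separation of variables, however, it still puts the two ends in one normal form and exchanges zero frequency with the superradiant threshold.

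Between the two ends the potential has a single barrier at every frequency. A monotonicity argument then reduces the resolvent estimate to a few boundary quantities. For superradiant frequencies we bound these using Whiting's transformation [17], which was first used on the real axis in [15]. The new point there is that the transformed potential is positive between its two finite singular points. This gives a bound that is polynomial in all frequencies and uniform at the threshold.

We prove the estimates uniformly for $\varepsilon>0$ and then let $\varepsilon\to0$. This strategy was proposed in [12] and used for charged fields in [13].

## 2. The two ends

We use Carter's separation [6]. On functions proportional to $e^{-i\omega\tau+im\varphi}$, with $\omega$ real, $P$ becomes an operator $\hat P(\omega)$. Its angular part is minus
$$\mathcal A(\omega)=-\frac1{\sin\theta}\partial_\theta\sin\theta\,\partial_\theta+\Big(\frac m{\sin\theta}-a\omega\sin\theta\Big)^2\ge0 .$$
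On an eigenfunction of $\mathcal A$ with eigenvalue $\lambda\ge0$, $\hat P$ reduces to
$$\mathcal L=\partial_x\Delta\partial_x-2iH\partial_x-iH'+\frac{K^2-H^2}{\Delta}-\lambda,$$
where
$$K=\omega(r^2+a^2)-am=k+\omega x(x+2r_+),\qquad H=K-\omega h'\Delta,$$
$$k=(r_+^2+a^2)(\omega-\omega_m),\qquad \omega_m=\frac{am}{r_+^2+a^2}.$$
A computation gives
$$(K^2-H^2)/\Delta=2\omega h'\big[\omega\big(4-e^2-2(a^2+e^2)/r\big)-am\big],$$
which is smooth in both charts. Define $\Theta$ by $\Theta'=H/\Delta$ and $\Theta|_{x=1}=0$. Then $\mathcal LU=F$ is equivalent to
$$(\Delta R')'+(K^2/\Delta-\lambda)R=e^{-i\Theta}F,\qquad R=e^{-i\Theta}U.\tag{2.1}$$

**Conventions.** In Sections 2–5 we assume $\omega k\neq0$. Let $N$ be any number with $N\ge N_0$ and $N\ge|\omega|+|m|+\sqrt\lambda$, where $N_0$ is a large absolute constant. We write $A\preceq B$ if $A\le N^CB$, and $A\asymp B$ if $A\preceq B\preceq A$. Constants depend only on the number of derivatives taken. Note that $|k|\le5N$.

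In either chart, $(\mathcal LU)^\flat=\mathcal L^\flat U^\flat$ with
$$\mathcal L^\flat=\partial_z\delta\,\partial_z-2i\mu\,\partial_z-i\mu'+\Lambda .\tag{2.2}$$
The coefficients, and a scale $\sigma$ attached to each end, are as follows.

| chart | $\delta$ | $\mu$ | $\mu(0)$ | $\sigma$ |
|---|---|---|---|---|
| near | $z(z+2\varepsilon)$ | $H$ | $k$ | $\kappa=\min(1,\lvert k\rvert+\varepsilon)$ |
| far | $z^2(1+2\varepsilon z)$ | $-z^2H$ | $\omega$ | $\nu=\min(1,\lvert\omega\rvert)$ |

Here $\Lambda=(K^2-H^2)/\Delta-\lambda$, with an extra term $2\varepsilon z$ in the far chart. The functions $\mu$ and $\Lambda$ are real and smooth on $[0,1]$. They are $O(N)$ and $O(N^2)$ respectively, with all derivatives. Put
$$z_1=\sigma N^{-3}.$$

**Lemma 4.** In either chart, for smooth $F$ and any prescribed value $U(0)$, the equation $\mathcal L^\flat U=F$ has a unique solution that is smooth up to $z=0$. With suprema over $[0,z_1]$,
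$$\sigma\sup|U'|\le C\big(N^2|U(0)|+\sup|F|+\sigma\sup|F'|\big),\tag{2.3}$$
$$\sigma^j\sup|U^{(j)}|\preceq|U(0)|+\sum_{i\le j}\sigma^i\sup|F^{(i)}|\qquad(j\ge1).\tag{2.4}$$

*Proof.* Differentiating $j\ge0$ times gives $\delta U^{(j+2)}+pU^{(j+1)}=G$, where
$$p=(j+1)\delta'-2i\mu,\qquad G=F^{(j)}+\sum_{i\le j}c_{ji}U^{(i)},\qquad c_{ji},\,c_{ji}'=O(N^2).$$
On $[0,z_1]$ we have $\operatorname{Re}p\ge0$, $|p|\ge|\delta'-2i\mu|\ge\sigma/2$ and $p'=O(N)$.

The function $Y=U^{(j+1)}-G/p$ vanishes at $0$ and solves $Y'+pY/\delta=-(G/p)'$. Hence $|Y(z)|\le\int_0^z|(G/p)'|$, and
$$\sigma|U^{(j+1)}(z)|\le C_j\sup|G|+2\int_0^z|G'| .$$
On the right, $U^{(j+1)}$ occurs only in a term $C_jN^2\int_0^z|U^{(j+1)}|$. Grönwall's inequality removes this term, since $N^2z_1/\sigma=1/N$. For $j=0$, inserting $\sup|U|\le|U(0)|+z_1\sup|U'|$ gives (2.3) when $N_0$ is large. Induction gives (2.4). Uniqueness follows from (2.3).

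For existence, note that $p(0)\ne0$ for every $j$, so there is a formal power series solution. By Borel's lemma we may assume that $U(0)=0$ and that $F$ vanishes to infinite order at $0$. In the variable $t=\int dz/\delta$, the homogeneous equation for $R=e^{-i\Theta}U$ is $R_{tt}+(\mu^2+\delta\Lambda)R=0$. Its coefficient has bounded variation and a positive limit as $z\to0$. So its solutions are bounded, and their $z$-derivatives grow at most like powers of $1/z$. Variation of constants from $z=0$ now gives a solution vanishing to infinite order. ∎

Call $U$ *regular* if it is smooth on $(0,\infty)$ and $U^\flat$ is smooth up to $z=0$ in both charts.

Let $U_H$ and $U_I$ solve $\mathcal LU=0$, with $U^\flat$ smooth and $U^\flat(0)=1$ in the near and far chart respectively. Put
$$R_H=e^{-i\Theta}U_H,\qquad R_I=e^{-i\Theta}U_I,\qquad \mathcal W=\Delta(R_HR_I'-R_H'R_I).$$
The flux $\Delta\operatorname{Im}(\bar RR')$ of a homogeneous solution is constant. Evaluating at the ends shows that it equals $-k$ for $R_H$ and $\omega$ for $R_I$.

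## 3. The region between the ends

Set
$$ds=\frac{dx}{\sqrt\Delta},\qquad u=\Delta^{1/4}e^{-i\Theta}U,\qquad f=\Delta^{1/4}e^{-i\Theta}F,$$
and write dots for $s$-derivatives. Equation (2.1) becomes
$$\ddot u+Qu=f,\qquad Q=\frac{K^2+\varepsilon^2/4}{\Delta}-\lambda-\frac14 .\tag{3.1}$$
These variables are invariant under the inversion: in both charts, $|ds|=|dz|/\sqrt\delta$, $\partial_z\Theta=\mu/\delta$ and $u=\delta^{1/4}e^{-i\Theta}U^\flat$.

Let $I=[s_-,s_+]$ be the region where $z\ge z_1$ in both charts, that is, $\kappa N^{-3}\le x\le N^3/\nu$. On $I$ we have $z^2\le\delta\le3N^3z^2$ and $|\mu|\preceq z$. Therefore
$$|ds|\le|dz|/z,\qquad |Q|\preceq1,\qquad |u|+|\dot u|\asymp z^{1/2}\big(|U^\flat|+|z\partial_zU^\flat|\big).\tag{3.2}$$
The length of $I$ is not bounded in terms of $N$. We control solutions on it through the shape of $Q$.

**Lemma 5.** On $0<x<\infty$, $Q$ is first nonincreasing and then nondecreasing.

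*Proof.* Since $\omega k\ne0$, $Q\to+\infty$ at both ends. If the lemma failed, $Q$ would take some value $c$ at four distinct points $r>r_+$. These would be roots of
$$K^2+\varepsilon^2/4-(c+\lambda+1/4)\Delta .$$
This is a quartic in $r$ with no cubic term, so its roots sum to zero. They cannot all be positive. ∎

For homogeneous solutions we will use the classical Sonin–Pólya identity
$$\frac d{ds}\big(|\dot u|^2+Q|u|^2\big)=\dot Q|u|^2.\tag{3.3}$$
Where $Q>0$, it shows that $\log(|\dot u|^2+Q|u|^2)$ varies by at most the total variation of $\log Q$.

Write
$$[u]_\pm=(|u|+|\dot u|)(s_\pm),\qquad \ell_\sigma(z)=\log\big(2+\min\{z/\sigma,1/z\}\big).$$

**Lemma 6.** Every solution of (3.1) satisfies, on $I$,
$$|\dot u|+|u|/\ell_\sigma(z)\preceq[u]_-+[u]_++\|f\|_{L^1(I)} .$$

*Proof.* We may take $u$ and $f$ real. Call the right side $B$, and let $s_0$ minimize $Q$ on $I$.

On $\{s\ge s_0,\ Q\ge0\}$ we have $\dot Q\ge0$, so $(\dot u^2+Qu^2)^{1/2}$ has derivative at least $-|f|$. Integrating back from $s_+$ gives $|\dot u|\preceq B$ there. The set $\{s\le s_0,\ Q\ge0\}$ is treated symmetrically.

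What remains is the interval $\{Q<0\}$, at whose endpoints $|\dot u|\preceq B$. Take a point of it where $\dot u\neq0$; changing signs, assume $\dot u>0$.

* If $u\ge0$ at this point, move right until $\dot u$ vanishes or the interval ends. Along the way $u\ge0$, so $\ddot u\ge f$.
* If $u<0$, move left in the same way. Along the way $u<0$, so $\ddot u\le f$.

In both cases $\dot u\preceq B$ at the starting point. Thus $\sup_I|\dot u|\preceq B$.

Next we show $|u|\preceq B$ at $x=1$. If $\max(\kappa,\nu)\ge10^{-2}$, this point is within $s$-distance $\log(100N^3)$ of an endpoint of $I$, and the claim follows. Otherwise $|k|,\varepsilon,|\omega|<10^{-2}$. Then $Q\le-1/16$ on $1\le x\le2$, an interval of $s$-length between $1/3$ and $1$. Either $u$ has a zero there, or integrating (3.1) gives $\min|u|\le48(2\sup|\dot u|+\|f\|_{L^1})$ there. Again the claim follows.

Finally, integrate $\dot u$ from whichever of $z=z_1$ and $z=1$ gives the better bound, using $|ds|\le|dz|/z$. ∎

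## 4. The Wronskian

In this section $\varepsilon>0$. Complex conjugation replaces $(\omega,m)$ by $(-\omega,-m)$, so we may assume $\omega>0$. The superradiant frequencies are then those with $k<0$.

**Lemma 7.** If $k<0<\omega$, then $|\mathcal W|^2\ge cN^{-5}\omega^5|k|$.

*Proof.* Write $R_H=\alpha\bar R_I+\beta R_I$. The values of the fluxes give
$$|\mathcal W|=2\omega|\alpha|,\qquad \omega|\beta|^2=\omega|\alpha|^2+|k| .$$
It therefore suffices to prove
$$|\beta|^2\le CN^5\omega^{-4}|\alpha|^2.\tag{4.1}$$

*Step 1: the transformed equation.* Put $y=r-1$, $q=2\omega$ and $k_0=k-q\varepsilon<0$. Then $\Delta=y^2-\varepsilon^2$ and $K=\omega\Delta+B$, where $B=qy+k_0$. The function $g=\exp(-i\int B/\Delta\,dy)\,R_H$ solves
$$(\Delta g'+2iBg)'-iqg+(\omega^2\Delta+2\omega B-\lambda)g=0 .\tag{4.2}$$
Near $x=0$, $g$ is $x^{-ik/\varepsilon}$ times a smooth function, and $\Delta g'+2iBg=O(x)$. Hence the extension of $g$ by zero to $y<\varepsilon$ solves (4.2) on $\mathbb R$ in distributions.

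As $y\to\infty$, after changing the phases of $\alpha$ and $\beta$,
$$g=\beta\,e^{i\omega y}y^{-1}(1+O(1/y))+\alpha\,e^{-i\omega y}y^{-1-2iq}(1+O(1/y)).\tag{4.3}$$
The factors in parentheses are smooth functions of $1/y$.

So $\hat g(\xi)=\int e^{i\xi y}g\,dy$ is smooth for $\xi\ne\pm\omega$. Transforming (4.2) gives
$$\big((\xi^2-\omega^2)\hat g'\big)'-2iq(\xi+\omega)\hat g'-iq\hat g+\big[\varepsilon^2(\xi^2-\omega^2)+2k_0(\xi+\omega)-\lambda\big]\hat g=0 .$$
Put $\xi=\omega\zeta$, $\eta=\xi-\omega$ and $G=|\eta|^{-iq}\hat g$. Then $G$ solves the real equation
$$\big((\zeta^2-1)G_\zeta\big)_\zeta+\Big[q^2\frac{\zeta+1}{\zeta-1}+\varepsilon^2\omega^2(\zeta^2-1)+2k_0\omega(\zeta+1)-\lambda\Big]G=0 .\tag{4.4}$$

*Step 2: the singular points.* The error terms in (4.3) are integrable, so their transforms are continuous. The integral $\int_1^\infty e^{i\eta y}y^{-1-2iq}dy$ equals $\Gamma(-2iq)(-i\eta)^{2iq}$ plus an entire function of $\eta$. Also $\int_1^\infty e^{i\rho y}y^{-1}dy=-\log|\rho|+O(1)$ as $\rho\to0$. It follows that
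$$|G|=|\beta|\,\big|\log(1+\zeta)\big|+O(1)\qquad(\zeta\downarrow-1),$$
$$G=A_0|\eta|^{-iq}+A_\pm|\eta|^{iq}+o(1)\qquad(\zeta\to1^\pm).$$
Here $A_0$ is the same on both sides, and $A_\pm=\alpha\,\Gamma(-2iq)e^{\pm\pi q}$. In particular
$$|A_-|^2\le|A_+|^2=\frac{\pi|\alpha|^2}{q(1-e^{-4\pi q})}.\tag{4.5}$$
The points $\zeta=-1$ and $\zeta=1$ are regular singular points of (4.4), with exponents $0,0$ and $\pm iq$. By the Frobenius expansions, the leading terms of $G$ also give the leading terms of $G_\zeta$.

*Step 3: the interval $\zeta>1$.* The flux $(\zeta^2-1)\operatorname{Im}(\bar GG_\zeta)$ is constant there, with value $2q(|A_+|^2-|A_0|^2)$.

As $\xi\to+\infty$, the part of $g$ away from $x=0$ has rapidly decaying transform. The singularity $x^{-ik/\varepsilon}$ gives $\hat g=O(\xi^{-1})$ and $\widehat{xg}=O(\xi^{-2})$. Since $\hat g'=i\varepsilon\hat g+i\,\widehat{xg}$,
$$\operatorname{Im}(\bar G\,\partial_\xi G)=\varepsilon|\hat g|^2+O(\xi^{-3}).$$
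The flux is therefore nonnegative, and $|A_0|\le|A_+|$.

*Step 4: the interval $-1<\zeta<1$.* With $\zeta=\tanh t$, equation (4.4) becomes $G_{tt}+VG=0$, where
$$V=q^2(1+\zeta)^2+(1-\zeta^2)\big[\varepsilon^2\omega^2(1-\zeta^2)+2|k_0|\omega(1+\zeta)+\lambda\big].$$
Let $\mathcal E=|G_t|^2+V|G|^2$, so that $\mathcal E_t=V_t|G|^2$. By Steps 2 and 3,
$$\mathcal E(-\infty)=4|\beta|^2,\qquad \mathcal E(+\infty)=8q^2(|A_0|^2+|A_-|^2)\le CN|\alpha|^2 .$$

On $-1<\zeta\le0$, each term of $V$ is nondecreasing, hence so is $\mathcal E$. On $0\le\zeta\le1$ we have $q^2\le V\le CN^2$. As $V$ is a polynomial in $\zeta$ of degree at most four, it has at most two intervals of decrease there. On each of them $\mathcal E/V$ is nondecreasing. Hence $\mathcal E(-\infty)\le(CN^2/q^2)^2\,\mathcal E(+\infty)$, which is (4.1). ∎

Now normalize the homogeneous solutions:
$$u_-=\kappa^{-1/2}\Delta^{1/4}R_H,\qquad u_+=\nu^{-1/2}\Delta^{1/4}R_I,\qquad W=u_-\dot u_+-\dot u_-u_+=\frac{\mathcal W}{\sqrt{\kappa\nu}} .$$
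By (2.3), $U_H^\flat$ and $U_I^\flat$ are $1+O(1/N)$ on their intervals $[0,z_1]$, with derivatives $O(N^2/\sigma)$. Thus
$$|u_\pm(s_\pm)|\asymp[u_\pm]_\pm\asymp1 .\tag{4.6}$$
This also holds when $\varepsilon=0$. The fluxes $J_\pm=\operatorname{Im}(\bar u_\pm\dot u_\pm)$ satisfy
$$J_-=-k/\kappa,\quad |J_-|\le5N,\qquad J_+=\omega/\nu\in[1,N].$$
They are nonzero, so $u_\pm$ and $\dot u_\pm$ never vanish.

**Proposition 8.** We have $|W|\succeq1$ and $[u_-]_\pm+[u_+]_\pm\preceq|W|$. Consequently $|u_\pm|\preceq|W|\,\ell_\sigma$ on $I$.

*Proof.* The last assertion follows from the others by Lemma 6. Put $\tilde W=\bar u_-\dot u_+-\dot{\bar u}_-u_+$. Expanding $u_+$ in the basis $u_-,\bar u_-$, and conversely, gives
$$|\tilde W|^2=|W|^2+4J_-J_+,\qquad 2iJ_-u_+=\tilde Wu_--W\bar u_-,\qquad 2iJ_+u_-=W\bar u_+-\overline{\tilde W}u_+ .\tag{4.7}$$
Hence $[u_-]_+\preceq1+|W|$ and $[u_+]_-\preceq(1+|W|)/|J_-|$. It remains to prove
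$$\text{(i) }\ |W|\succeq1,\qquad\qquad\text{(ii) }\ [u_+]_-\preceq1+|W| .$$
Let $C_1\ge2$ be an absolute constant, to be fixed in Case A.

**Case A: $|J_-|\le N^{-C_1}$.** Here $\varepsilon\le\kappa\le2\varepsilon$. Normalize $s$ by $x=\varepsilon(\cosh s-1)$. Then $\sqrt\Delta=\varepsilon\sinh s$, and $s_-$ lies between two constant multiples of $N^{-3/2}$. We have
$$Q=Z^2-\lambda-\frac14+\frac1{4\sinh^2s},\qquad Z=\frac K{\sqrt\Delta}=\omega(x+2r_+)\tanh\frac s2+\frac k{\varepsilon\sinh s}.$$
On $I$ the last term of $Z$ is $O(N^{-1/2})$, and its derivative is $O(N^{-1/2})/\sinh s$. So
$$\dot Z\ge\frac{Z-O(N^{-1/2})}{\sinh s},\qquad Z(s_-)=O(N^{-1/2}),\qquad Z(s_+)\ge cN^3 .$$
Let $s_1$ be the first point of $I$ where $Z^2=\lambda+1/4$. Then $Z(s_1)\ge1/2$. For $s\ge s_1$, $Z$ increases and $\frac d{ds}Z^2\ge1/(4\sinh s)$.

*An upper bound for $\dot u_+(s_1)$.* On $[s_1,s_+]$ we have $Q\ge1/(4\sinh^2s)$. For $s\ge s_2=\max(s_1,2)$ we have $\dot Q\ge0$, because $\sinh^2s\ge2\cosh s$ there. By (3.3) and (4.6), $|\dot u_+|^2+Q|u_+|^2\preceq1$ at $s_2$. If $s_1<s_2$, then $Q\asymp1$ on $[s_1,s_2]$, and (3.3) with Lemma 5 carries this bound to $s_1$. Thus
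$$|\dot u_+(s_1)|\preceq1 .\tag{4.8}$$

*A lower bound for $u_-$.* Let $p(s)=(\sinh s)^{1/2}P_{-1/2}(\cosh s)$, where $P_{-1/2}$ is the Legendre function. Then
$$p>0,\qquad \ddot p+\frac p{4\sinh^2s}=0 .$$
The function $P_{-1/2}(\cosh s)$ is smooth and even, with value $1$ at $s=0$. The ratio $p(s)/s$ has a positive limit at infinity. Since $p$ is concave, it follows that
$$\dot p\ge c,\qquad p\dot p\ge c,\qquad \int_{s_-}^\infty p^{-2}\,ds\le C\log N .$$

Let $\varrho=(\kappa/\varepsilon)^{1/2}|u_-|$ and $\chi=\varrho/p=|U_H|/P_{-1/2}(\cosh s)$. The modulus of a solution satisfies $\ddot\varrho+Q\varrho\ge0$. On $[s_-,s_1]$ we have $Q\le1/(4\sinh^2s)$, so $p^2\dot\chi$ is nondecreasing there.

At $s_-$, (2.3) gives $\chi=1+O(1/N)$ and $p^2|\dot\chi|\le CN^2s_-^2\le C/N$. Hence on $[s_-,s_1]$, for $N_0$ large,
$$\chi\ge1-\frac{C\log N}N\ge\frac12,\qquad \dot\varrho\ge\frac{\dot p}2-\frac C{Np}\ge\frac{\dot p}4 .$$
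That is,
$$|u_-|\ge cp,\qquad|\dot u_-|\ge c\qquad\text{on }[s_-,s_1].\tag{4.9}$$

*Conclusion of Case A.* By (4.8) and (4.9), $\vartheta=|\dot u_+/\dot u_-|(s_1)\le N^{C_0}$, with $C_0$ independent of $C_1$. Since $\operatorname{Im}(u_\pm/\dot u_\pm)=-J_\pm/|\dot u_\pm|^2$,
$$|W|=|\dot u_-\dot u_+|\,\Big|\frac{u_-}{\dot u_-}-\frac{u_+}{\dot u_+}\Big|\ge\frac{J_+}\vartheta-|J_-|\vartheta\ge N^{-C_0}-N^{C_0-C_1}.$$
Fix $C_1=2C_0+2$. This proves (i).

The derivative of $u_+/u_-$ is $W/u_-^2$. Therefore
$$\frac{u_+}{u_-}(s_-)=\Big(\frac{\dot u_+}{\dot u_-}-\frac W{u_-\dot u_-}\Big)(s_1)-W\int_{s_-}^{s_1}\frac{ds}{u_-^2}.$$
By (4.8) and (4.9), the modulus of this is $\preceq1+|W|$. Together with $\dot u_+=(W+\dot u_-u_+)/u_-$ and (4.6), this proves (ii).

**Case B: $|J_-|>N^{-C_1}$.** Now (ii) follows from (4.7). If $k>0$, then $J_-J_+<0$, and (4.7) gives $|W|^2\ge4|J_-J_+|$, which is (i).

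Let $C_2>3$ be another absolute constant. If $k<0$ and $\omega\ge N^{-C_2}$, Lemma 7 gives $|W|^2\ge cN^{-5}\omega^4|J_-J_+|\succeq1$.

Suppose finally that $\omega<N^{-C_2}$. The interval $N^2\le x\le(N\omega)^{-1}$ lies in $I$. On it $|K|/x\le10/N$, so $Q\le-1/16$. Its $s$-length $T$ is at least $\frac12\log\frac1{N^3\omega}$. By (ii) and Lemma 6, on this interval
$$|u_+|+|\dot u_+|\preceq(1+|W|)\log(2+1/\omega).$$
Also $\frac{d^2}{ds^2}|u_+|\ge|u_+|/16$ there. By the maximum principle, the value of $|u_+|$ at the midpoint is at most $2e^{-T/8}$ times its maximum on the interval. Evaluating the flux at the midpoint gives
$$1\le J_+\le N^C\omega^{1/16}\log^2(2+1/\omega)\,(1+|W|)^2,$$
with $C$ independent of $C_2$. For $C_2$ large this forces $|W|\ge1$. ∎

## 5. Resolvent estimates

We continue to assume $\varepsilon>0$. With suprema over both charts, define
$$\|U\|_{X_j}=\max_{i\le j}\ \sup\frac{(z+\sigma)^{i+1/2}\,|\partial_z^iU^\flat|}{\ell_\sigma(z)},\qquad \|F\|_{Y_j}=\max_{i\le j}\ \sup\frac{(z+\sigma)^i\,|\partial_z^iF^\flat|}{1+\sigma^{1/2}(z+\sigma)^{-1}} .$$

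**Proposition 9.** For regular $F$, the equation $\mathcal LU=F$ has a unique regular solution. For $j\ge1$ it satisfies $\|U\|_{X_j}\preceq\|F\|_{Y_j}$.

*Proof.* Normalize $\|F\|_{Y_j}=1$. Let $U^0_-$ and $U^0_+$ be the solutions given by Lemma 4 with $U^\flat(0)=0$, in the near and far chart respectively. Since $W\ne0$, there are unique constants $b_\pm$ such that
$$U^0_-+b_-\kappa^{-1/2}U_H=U^0_++b_+\nu^{-1/2}U_I .$$
This function is the unique regular solution $U$.

On $[0,z_1]$ we have $\sigma^i|\partial_z^iF^\flat|\le2\sigma^{-1/2}$ for $i\le j$. By Lemma 4 and (3.2), $[u^0_\pm]_\pm\preceq1$. Moreover,
$$\int_I\ell_\sigma|f|\,ds\preceq\sum_{\text{charts}}\int_0^1\Big(\log\Big(2+\frac1z\Big)+\frac{\sigma^{1/2}\log(2+z/\sigma)}{z+\sigma}\Big)\frac{dz}{z^{1/2}}\le C .$$
Integrating $\frac d{ds}(u_-\dot u-\dot u_-u)=u_-f$ over $I$ gives
$$b_+W=\int_Iu_-f\,ds+(u_-\dot u^0_--\dot u_-u^0_-)(s_-)-(u_-\dot u^0_+-\dot u_-u^0_+)(s_+).$$
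Proposition 8 yields $|b_+|\preceq1$. Using $u_+$ in place of $u_-$ gives $|b_-|\preceq1$.

Lemma 4 now gives the required bounds on both intervals $[0,z_1]$, and also $[u]_\pm\preceq1$. By Lemma 6 and (3.2),
$$|U^\flat|+|z\partial_zU^\flat|\preceq z^{-1/2}\ell_\sigma\qquad\text{on }I .$$
On $I$ we have $z\asymp z+\sigma$. The functions $z^2/\delta$, $z\delta'/\delta$ and $z\mu/\delta$ are $\preceq1$ there, with all their $z\partial_z$-derivatives. The bounds for higher derivatives therefore follow from equation (2.2). ∎

**Summation over angular modes.** Fix $m$. The eigenvalues $\lambda_l$, $l\ge|m|$, of $\mathcal A(\omega)$ are simple. Let $S_l$ be the normalized eigenfunctions. Since $\mathcal A+2am\omega=-\Delta_{S^2}+a^2\omega^2\sin^2\theta$, the min–max principle gives
$$l(l+1)\le\lambda_l+2am\omega\le l(l+1)+\omega^2 .$$
So we may take $N=N_0(1+l+|\omega|)$. Self-adjointness and the eigenvalue equation give
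$$|\langle F,S_l\rangle|\le C_n\langle\omega\rangle^{2n}\langle l\rangle^{-2n}\|F\|_{H^{2n}(S^2)},\qquad \|S_l\|_{H^{2n}(S^2)}\le C_nN^{2n}.$$

Define $X_{j,d}$ and $Y_{j,d}$ by replacing absolute values with $H^d(S^2)$ norms. Apply Proposition 9 to each coefficient and sum in $l$. This shows that $\hat P(\omega)$ is invertible on regular $C^\infty(S^2)$-valued functions with azimuthal number $m$, and that
$$\|\hat P(\omega)^{-1}F\|_{X_{j,d}}\le C\langle\omega\rangle^{d'}\|F\|_{Y_{j,d'}}\qquad(j\ge1).\tag{5.1}$$
Here $C$ and $d'$ depend only on $j$ and $d$.

**Derivatives in frequency.** Put
$$\gamma(\omega)=\min(1,|\omega|,|\omega-\omega_m|)\le\min(\kappa,\nu),\qquad w_{j,\sigma}(z)=(z+\sigma)^{-j-1/2}\ell_\sigma(z).$$
The weight $w_{j,\sigma}$ is nonincreasing in $\sigma$.

Let $F$ be a smooth function on spacetime, supported in $\{1\le\tau\le L,\ 0\le x\le L\}$. Let $F_m$ be its azimuthal modes, and set
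$$\hat F_m=\int e^{i\omega\tau}F_m\,d\tau,\qquad U_m(\omega)=\hat P(\omega)^{-1}\hat F_m(\omega).$$

**Proposition 10.** $U_m$ is smooth in $\omega\notin\{0,\omega_m\}$. For all $i,j,d,n$ there are $d'$ and $C$, depending only on these integers and $L$, such that
$$\|\partial_\omega^i\partial_z^jU_m^\flat(\omega,z)\|_{H^d(S^2)}\le C\|F\|_{C^{d'}}\,(1+|\omega|+|m|)^{-n}\,\gamma^{-i}\,w_{j,\gamma}(z).\tag{5.2}$$

*Proof.* The operator $\hat P$ is a quadratic polynomial in $\omega$. By (5.1), its inverse is locally uniformly bounded on the Fréchet space of regular functions. Taking difference quotients shows that $U_m$ is smooth in $\omega$, with
$$\hat P\,\partial_\omega^iU_m=\partial_\omega^i\hat F_m-\tbinom i1(\partial_\omega\hat P)\,\partial_\omega^{i-1}U_m-\tbinom i2(\partial_\omega^2\hat P)\,\partial_\omega^{i-2}U_m .$$
By (2.2), $\partial_\omega\hat P$ and $\partial_\omega^2\hat P$ have order at most one in $\partial_z$. Their coefficients are smooth in both charts and of size $O(1+|\omega|+|m|)$. Since
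$$\gamma\,(z+\sigma)^{-3/2}\ell_\sigma\le C\sigma^{1/2}(z+\sigma)^{-1},$$
we obtain
$$\gamma\|(\partial_\omega\hat P)U\|_{Y_{j,d}}+\gamma^2\|(\partial_\omega^2\hat P)U\|_{Y_{j,d}}\le C\langle\omega\rangle\|U\|_{X_{j+1,d+1}} .$$
All the norms $\|\partial_\omega^i\hat F_m\|_{Y_{j,d}}$ decay faster than any power of $|\omega|+|m|$. By (5.1) and induction on $i$, so do the quantities $\gamma^i\|\partial_\omega^iU_m\|_{X_{j,d}}$. Each of these bounds uses finitely many derivatives of $F$. Finally, $w_{j,\sigma}\le w_{j,\gamma}$. ∎

## 6. Proof of Theorem 1

Let $\Psi$ be $\psi$ multiplied by a smooth function of $t^*$ that vanishes for $t^*\le1/2$ and equals $1$ for $t^*\ge1$. Then $F=P\Psi$ is as in Proposition 10, with $L=L(x_0)$. Local energy estimates give $\|F\|_{C^{d'}}\le C\|\psi\|_{(d)}$, uniformly in $(a,e)$. They also give (1.1) for $0\le t^*\le1$.

It therefore suffices to prove (1.1), with $\|F\|_{C^{d'}}$ on the right, for the forward solution $\Psi$ of $P\Psi=F$ with any such $F$. This solution vanishes for $\tau<1$.

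**Step 1: if $\varepsilon>0$, then $\hat\Psi_m=U_m$ for almost every $\omega$.**

By Theorem S, $\Psi\in L^2_\tau H^1(\{0\le x\le X\})$ for every $X$. By Plancherel's theorem there is a sequence $\eta\downarrow0$ along which, for almost every real $\omega$,
$$\hat\Psi_m(\omega+i\eta)\to\hat\Psi_m(\omega)\quad\text{in }H^1_{\rm loc}([0,\infty)\times S^2).$$

Fix such an $\omega\notin\{0,\omega_m\}$, and fix $l$. The simple eigenvalue $\lambda_l$ and its spectral projection extend analytically to a complex neighbourhood of $\omega$. Projecting $\hat\Psi_m(\omega+i\eta)$ gives solutions $V_\eta$ of the radial equation, with $V_\eta\to V_0$.

By energy boundedness, the $L^2$ norm of $\Psi$ on $\{t^*=t\}$ grows at most linearly. So for $\eta>0$ its transform in $t^*$ lies in $L^2$. Since $\tau-t^*=-r+O(\log r)$ and $\Theta=-(\omega+i\eta)r+O(\log r)$, the function $e^{-i\Theta}V_\eta$ does not grow exponentially as $r\to\infty$. For $x>L$ it is thus a multiple of the outgoing Jost solution of (2.1).

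In the tortoise coordinate the potential is $O(r^{-2})$. By its Volterra equation, the Jost solution is therefore continuous in $\lambda$ and in the nonzero frequency, up to the real axis. Hence $V_0$ is a multiple of $U_I$ for $x>L$.

It follows that $V_0-\langle U_m,S_l\rangle$ is a multiple of $U_I$ lying in $H^1$ near $x=0$. A basis of homogeneous solutions is $U_H$, $e^{2i\Theta}\bar U_H$. The second is not in $H^1$ near $x=0$, because $k\ne0$. So the difference is also a multiple of $U_H$. It vanishes because $\mathcal W\ne0$.

**Step 2: Fourier inversion for $\varepsilon>0$.**

Fix a chart, a point with $z>0$, and $\tau\ge1$. Let $\phi=\partial_z^j\Gamma^n\Psi_m^\flat$ at that point, as a function of time, and let $\Phi$ be its Fourier transform. By (5.2) and Sobolev embedding on $S^2$,
$$|\partial_\omega^i\Phi|\le D_m\langle\omega\rangle^{-2}\gamma^{-i}w_{j,\gamma}(z)\quad(i\le2),\qquad D_m=C\langle m\rangle^{-2}\|F\|_{C^{d'}} .$$
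In particular $\Phi\in L^1$, since $z>0$.

We use causality to insert a factor that vanishes at both singular frequencies. Put
$$\Pi(\omega)=\big(1-e^{2i\omega\tau}\big)^{j+2}\big(1-e^{2i(\omega-\omega_m)\tau}\big)^{j+2}=1+\sum_{p=1}^{2j+4}c_p\,e^{2ip\omega\tau},\qquad|c_p|\le C_j .$$
Since $\phi((1-2p)\tau)=0$ for $p\ge1$,
$$2\pi\phi(\tau)=\int e^{-i\omega\tau}\,\Pi(\omega)\,\Phi(\omega)\,d\omega .$$
Choose $\chi_0\in C_c^\infty((-1,1))$ equal to $1$ on $[-1/2,1/2]$, and set
$$\chi(\omega)=\big(1-\chi_0(\tau\omega)\big)\big(1-\chi_0(\tau(\omega-\omega_m))\big).$$

The support of $1-\chi$ has measure at most $4/\tau$. On it $\gamma\le1/\tau$, and
$$|\Pi|\le C(\gamma\tau)^{j+2},\qquad w_{j,\gamma}\le(\gamma\tau)^{-j-3/2}\,w_{j,1/\tau}.$$
This part of the integral is at most $CD_m\tau^{-1}w_{j,1/\tau}$.

On the support of $\chi$ we have $\gamma\ge1/(2\tau)$. Thus $w_{j,\gamma}\le Cw_{j,1/\tau}$ and $|\chi^{(i)}|\le C\gamma^{-i}$. Expand $\Pi$ and integrate by parts twice in each term, using $|1-2p|\ge1$. This part is at most
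$$CD_m\,\tau^{-2}\,w_{j,1/\tau}\int_{\gamma\ge1/(2\tau)}\gamma^{-2}\langle\omega\rangle^{-2}\,d\omega\le CD_m\,\tau^{-1}w_{j,1/\tau}.$$

The quantity $\tau^{-1}w_{j,1/\tau}(z)$ is exactly the weight in (1.1). Summing over $m$ proves (1.1) for $z>0$. It extends to the horizon by continuity. The constants do not depend on $(a,e)$.

**Step 3: the extremal case.**

Let $a^2+e^2=1$. Replace $(a,e)$ by $(\rho a,\rho e)$ and let $\rho\uparrow1$, keeping $F$ fixed in the coordinates $(\tau,x,\theta,\varphi)$. The coefficients of $P$ converge smoothly on compact subsets of $\{x\ge0\}$, and $x=0$ is a null outflow boundary for every $\rho$.

Local energy estimates bound the forward solutions in $C^\infty_{\rm loc}(\{x\ge0\})$, uniformly in $\rho$. By compactness and uniqueness, they converge in that space to the extremal forward solution. The uniform estimate (1.1) passes to the limit. ∎

We record a consequence of Step 3. By (1.1), the convergence also holds in tempered distributions in $\tau$. By the Arzelà–Ascoli theorem, the bounds (5.2) pass to the limit. So also for $\varepsilon=0$, the transform $\hat\Psi_m$ agrees, away from $\{0,\omega_m\}$, with a regular solution $U_m$ satisfying (5.2).

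## 7. Proof of Theorem 3

Let $\mathcal D_j$ consist of the data for which $\tau^{1/2-j}\sup_{S^2}|\partial_r^j\psi|_{x=0}\to0$. It is a linear subspace, and it is closed by Theorem 1. We construct a solution that lies in none of the $\mathcal D_j$. We may assume $a>1/2$.

**Choice of mode.** Let $m>0$, and let $\lambda$ be the lowest eigenvalue of $\mathcal A(\omega)$. The trial function $\sin^m\theta\,e^{im\varphi}$ gives $\lambda\le m+(m-a\omega)^2$. At $\omega=\omega_m=am/(1+a^2)$ this yields
$$4\omega_m^2-\lambda-\frac14\ge\frac{(4a^2-1)m^2}{(1+a^2)^2}-m-\frac14 .$$
Fix $m$ for which the right side is positive. On extremal Kerr, $m=2$ works. From now on $k>0$ is small, $N$ is fixed, and constants are independent of $k$.

Since $\varepsilon=0$, we have $K/x=k/x+\omega(x+2)\ge2\omega$. Hence $0<c\le Q\le C$ on $I$. Lemma 5, (3.3) and (4.6) give $|W|\le C$, that is,
$$|\mathcal W|\le Ck^{1/2}.\tag{7.1}$$

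**Choice of source.** Take $F=b(\tau)f_0(x)S(\theta,\varphi)$, where $S$ is the lowest eigenfunction at $\omega_m$. Choose the support in a small neighbourhood of a sphere with $x=x_0/2$ and $t^*$ slightly negative. The forward solution $\Psi$ then solves the homogeneous equation in $t^*\ge0$, with data in $\mathcal D$. We can arrange that
$$\hat b(\omega_m)\ne0,\qquad \int e^{-i\Theta}R_If_0\,dx\ne0\ \text{ at }\omega=\omega_m .$$
This makes sense because the Jost solution $R_I$ is continuous in $\omega$ near $\omega_m\ne0$, on compact subsets of $x>0$.

Let $V(\omega,x)$ be the coefficient of $U_m$ along the lowest eigenfunction. Then $\mathcal LV=\beta(\omega)f_0$, where $\beta$ is continuous and $\beta(\omega_m)\ne0$. Green's formula for (2.1) gives
$$V(\omega,0)\,\mathcal W=\beta(\omega)\int e^{-i\Theta}R_If_0\,dx .$$
By (7.1), $|V(\omega,0)|\ge ck^{-1/2}$.

Differentiate the radial equation $j$ times at $x=0$, using $H(0)=k$ and $H'(0)=2\omega$. This gives
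$$2ik\,V^{(j+1)}=\big(j(j+1)+\Lambda(0)-2i(2j+1)\omega\big)V^{(j)}+O\Big(\sum_{i<j}|V^{(i)}|\Big).$$
The coefficient of $V^{(j)}$ stays away from zero, because $\Lambda$ is real. By (5.2), $|V^{(i)}(\omega,0)|\le Ck^{-i-1/2}$. Induction on $j$ gives
$$|\partial_x^jV(\omega,0)|\ge c_j\,k^{-j-1/2}\qquad\text{for small }k>0.\tag{7.2}$$

**Conclusion.** Suppose the data of $\Psi$ lie in $\mathcal D_j$. For small $\rho>0$ consider the $L^2(S^2)$-valued functions
$$G_\rho(\xi)=\rho^{j+1/2}\,\partial_x^jU_m(\omega_m+\rho\xi,0).$$
For $\chi\in C_c^\infty((0,\infty))$, with $\hat\chi(t)=\int e^{i\xi t}\chi(\xi)\,d\xi$,
$$\int G_\rho\,\chi\,d\xi=\rho^{j+1/2}\int e^{i\omega_m\tau}\,\hat\chi(\rho\tau)\,\partial_x^j\Psi_m(\tau,0)\,d\tau .$$
Since $\partial_x^j\Psi_m(\tau,0)=o(\tau^{j-1/2})$, this tends to zero as $\rho\to0$, by dominated convergence in the variable $\rho\tau$. By (5.2), the $G_\rho$ are uniformly Lipschitz on $[1/2,2]$. Hence $G_\rho(1)\to0$ in $L^2(S^2)$, contradicting (7.2). So $\mathcal D_j$ is a proper subspace.

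Finally, take data outside $\mathcal D_1$. There are times $\tau_n\to\infty$ at which $|\partial_r\psi|\ge c\tau_n^{1/2}$ somewhere on the horizon. In the near chart, Theorem 1 gives $|\partial_r^2\psi|\le C\tau^{3/2}$ and $|\nabla_{S^2}\partial_r\psi|\le C\tau^{1/2}$. So half of this lower bound persists on $\{0\le x\le c'/\tau_n\}$ times a spherical cap of fixed size. Therefore $E(\tau_n)\ge c''>0$. ∎
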